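\documentclass[12pt, letterpaper]{amsart}
\usepackage{fullpage,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FS}{\mathrm{FS}}
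\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rea}{Re}

\begin{document}

\title{Demailly's Approximation Theorem on Normal Complex Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Demailly's approximation theorem from compact complex manifolds to all compact normal complex spaces. Every quasi-plurisubharmonic function on such a space is a decreasing limit of functions with analytic singularities, with arbitrarily small loss of positivity and with convergence of Lelong numbers. The space need not be projective or K\"ahler, and no condition other than normality is placed on its singularities. The statement fails for locally reducible spaces.

The proof adapts the method of multipliers along strata that Polstra introduced to compare symbolic and ordinary powers of ideals. It gives a plurisubharmonic substitute for the supremum of a function over small balls, and rests on a Chevalley--Izumi inequality that is uniform in the point, the scale, and the function.
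\end{abstract}
\maketitle

\section{Introduction}

All complex spaces in this article are reduced. The poles of a plurisubharmonic (psh) function can be very complicated, and many arguments in complex geometry begin by replacing them with the poles of an ideal. A function $\psi$ on a compact complex space has \emph{analytic singularities} if there are a coherent ideal $\fa$ and a rational number $a>0$ so that $\psi=a\log|\fa|+O(1)$ and $\psi$ is smooth outside the zero set of $\fa$. On manifolds, the replacement is provided by a theorem of Demailly \cite{Dem92}.

\begin{theorem}[Approximation on Manifolds]\label{thm intro}
Let $X$ be a compact complex manifold with a Hermitian form $\omega$, and let $\varphi$ be a $\theta$-psh function. Then $\varphi$ is a decreasing limit of $(\theta+\eps_m\omega)$-psh functions $\varphi_m$ with analytic singularities, where $\eps_m\to0$ and the Lelong numbers of $\varphi_m$ converge to those of $\varphi$.
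\end{theorem}

This theorem underlies the numerical characterization of the K\"ahler cone \cite{DP04} and the theory of big classes \cite{Bou04}. The minimal model program forces one to work on singular spaces, which raises the following problem.

\begin{question}[Approximation Problem]\label{question}
Does Theorem~\ref{thm intro} hold on compact normal complex spaces?
\end{question}

Demailly's proof uses the Ohsawa--Takegoshi theorem at each point of $X$, which is not available at singular points. The usual substitute is to approximate on a resolution and push forward, cf.\ \cite{DHP24,HP24}. This creates poles along the singular locus of $X$, and the inequality $\varphi_m\geq\varphi$ is lost. The closest results known to us are the following.
\begin{itemize}
\item Continuous strictly psh functions on complex spaces can be smoothed, \cite{Ric68}.
\item On a projective variety, $\omega$-psh functions in a Hodge class are decreasing limits of smooth ones, \cite{CGZ13}.
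\item On a locally irreducible compact K\"ahler space, $\omega$-psh functions in a K\"ahler class are decreasing limits of continuous ones, \cite{CC25}.
\item The envelope property, a non-Archimedean counterpart of the question, holds for unibranch projective varieties over suitable fields, \cite{Wu26,FHX26}.
\end{itemize}
The first three results produce functions without poles, so they do not see Lelong numbers. The fourth concerns algebraic varieties. To our knowledge Question~\ref{question} was open, even for K\"ahler spaces.

\subsection*{Summary of Main Results}
Let $X$ be a connected compact normal complex space, $\omega$ a Hermitian form, and $\theta$ a continuous real $(1,1)$-form. Fix a distance on $X$ that is locally bi-Lipschitz to the Euclidean distance of local embeddings, and write $\BB(x,r)$ for closed balls. For a $\theta$-psh function $\varphi$ set
\[
M_\varphi(x,\tau):=\sup_{\BB(x,e^\tau)}\varphi,\qquad s(\varphi,x):=\liminf_{\tau\to-\infty}\frac{M_\varphi(x,\tau)}{\tau}.
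\]
The \emph{slope} $s(\varphi,x)$ is the Lelong number when $x$ is a smooth point. If $E$ is a prime divisor on a smooth modification of $X$, then $\nu_E(\varphi)$ denotes the generic Lelong number of the pullback of $\varphi$ along $E$. We answer Question~\ref{question} affirmatively.

\begin{maintheorem}\label{main approximation}
Let $\varphi$ be a $\theta$-psh function on a compact normal complex space $X$. There exist numbers $\eps_m\to0$ and $(\theta+\eps_m\omega)$-psh functions $\varphi_m$ with analytic singularities so that:
\begin{enumerate}
\item $\varphi_m$ decreases to $\varphi$ at every point of $X$;
\item $\varphi_m(x)\leq M_\varphi(x,\tau)+\eps_m(1-\tau)$ for all $x\in X$ and $\tau\leq 0$;
\item $s(\varphi,x)-\eps_m\leq s(\varphi_m,x)\leq s(\varphi,x)$ for all $x\in X$;
\item $\nu_E(\varphi_m)\to\nu_E(\varphi)$ for every prime divisor $E$ over $X$.
\end{enumerate}
\end{maintheorem}

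The method comes from commutative algebra. The containment $I^{(hn)}\subseteq I^n$ in regular rings follows from subadditivity of multiplier ideals \cite{ELS01}, a close relative of Theorem~\ref{thm intro}. For strongly $F$-regular rings, Polstra \cite{Pol24} does without subadditivity. He replaces Frobenius powers by splitting ideals, which behave better, and traps the latter between two Frobenius powers. To do so he finds a multiplier for each prime in a stratification of the singular locus and passes from one stratum to the next with a uniform Chevalley lemma, extending the treatment of isolated singularities in \cite{HKV09}.

We follow this plan, although no theorem about rings of prime characteristic is used. The function $M_\varphi$ plays the part of the Frobenius power. It is psh in a coordinate chart of a manifold, but need not be on a singular space. We construct a psh substitute trapped between $M_\varphi(x,K\tau)$ and, up to a small error, $M_\varphi(x,\tau)$. Its Legendre transform gives the following singular version of the attenuation of poles of Kiselman and Demailly \cite{Kis78,Dem94}. For $\eps>0$ put
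\[
\varphi^{[\eps]}(x):=\inf_{\tau\leq0}\big(M_\varphi(x,\tau)+\eps(1-\tau)\big).
\]

\begin{maintheorem}\label{main attenuation}
Let $\varphi$ be a $\theta$-psh function on a compact normal complex space. For every $\eps>0$ there exist $c>0$ and a $(\theta+\eps\omega)$-psh function $u$ so that $\varphi^{[c]}\leq u\leq\varphi^{[\eps]}$.
\end{maintheorem}

The passage between strata uses the next theorem, our uniform Chevalley lemma. Let $\pi:Y\to X$ be the resolution fixed in Section~\ref{section preliminary}, and define $M^Y_v(y,\tau)$ as the supremum of $v\circ\pi$ over the ball of radius $e^\tau$ about $y\in Y$.

\begin{maintheorem}\label{main chevalley}
There exists $K_0\geq1$ with the following property. For every $K\geq1$ there are $C\geq1$ and $\tau_0<0$ so that for all $y\in Y$, $\tau\leq\tau_0$, and psh functions $v\leq 0$ on a neighborhood of $\BB(\pi(y),e^{\tau/K_0})$,
\[
M^Y_v(y,K\tau)\geq C\,M_v(\pi(y),\tau).
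\]
\end{maintheorem}

\begin{remark}
In \cite{Pol24} the estimates on the strata are multiplied together, which costs a fixed power. Such a loss would change the cohomology class here. We instead move weight from one stratum to the next in many small steps, each at its own scale; see Theorem~\ref{thm scales}. The total loss is then arbitrarily small.
\end{remark}

\begin{remark}
Several other ingredients have precedents. Main Theorem~\ref{main chevalley} is a uniform version of Izumi's theorem \cite{Izu85}, whose psh form at a fixed point is studied in \cite{Pan25}. Propagation along curves in an exceptional fiber is in the spirit of \cite{BFJ14}. Finite projections are used as in \cite{AN64,FN80}, and suprema over balls are glued as in \cite{BK07}. Extension from a subvariety followed by a maximum is a technique of \cite{Ric68,DP04,CT15}.
\end{remark}

\subsection*{Paper Organization}
Section~\ref{section preliminary} collects preliminary results. Section~\ref{section chevalley} proves Main Theorem~\ref{main chevalley}, and Section~\ref{section multipliers} proves Main Theorem~\ref{main attenuation}. Section~\ref{section analytic} proves Main Theorem~\ref{main approximation}, gives an application, and shows that normality cannot be omitted.

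\section{Preliminary Results}\label{section preliminary}

\subsection{Plurisubharmonic Functions on Complex Spaces}
Smooth functions and forms on a complex space $V$ are local restrictions of smooth functions and forms under local embeddings. Let $\varphi:V\to[-\infty,\infty)$ be upper semicontinuous and not identically $-\infty$ on any nonempty open set. It is \emph{$\theta$-psh} if for each holomorphic disc $\gamma$, the function $\varphi\circ\gamma$ is identically $-\infty$ or $\gamma^*\theta$-subharmonic. By \cite{FN80}, a $0$-psh function is the same as a local restriction of a psh function. We use these standard facts, see \cite{FN80,Dem85}.
\begin{enumerate}
\item[(F1)] Let $A\subseteq V$ be a nowhere dense analytic set. A $\theta$-psh function equals at each point its upper limit along $V\setminus A$. If $V$ is normal, this upper limit extends to $V$ any $\theta$-psh function on $V\setminus A$ that is locally bounded above near $A$.
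\item[(F2)] If $V$ has pure dimension $n$, $p$ is a finite map of $V$ onto a domain in $\CC^n$, and $v$ is psh, then $\zeta\mapsto\max_{p^{-1}(\zeta)}v$ is psh.
\item[(F3)] For $\eps>0$, each point has a neighborhood with a smooth function $q$ so that $\theta\leq dd^cq\leq\theta+\eps\omega$.
\end{enumerate}
A regularized maximum \cite[I.5.18]{Dem12} of smooth $\theta$-psh functions is smooth and $\theta$-psh. It can be taken as close as we like to the maximum, and it ignores any function lying below another by a prescribed margin.

\subsection{Ideals and Permissible Blowups}
For a coherent ideal $\fa$ on a compact space, let $|\fa|^2=\sum_\alpha\xi_\alpha^2\sum_l|g_{\alpha l}|^2$, where the $g_{\alpha l}$ are local generators and the $\xi_\alpha$ are cutoff functions without common zero. We scale so that $\log|\fa|\leq-1$. The function $|\fa|$ is Lipschitz. For $A\gg0$ the form $A\omega+dd^c\log|\fa|$ extends to a Hermitian form on the blowup of $\fa$, cf.\ \cite[Sections 2 and 3]{DP04}. In particular $\log|\fa|$ is $A\omega$-psh.

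By Hironaka's theorem \cite{AHV18,BM97}, there is a sequence of blowups
\[
Y=X_k\to X_{k-1}\to\cdots\to X_0=X
\]
with $Y$ smooth, whose centers $Z_i\subseteq X_i$ are smooth and nowhere dense, and so that $X_i$ is normally flat along $Z_i$. The intermediate spaces have pure dimension $n=\dim X$ but need not be normal. Give $X_i$ a Hermitian form $\omega_i$, with $\omega_0=\omega$, and a distance $\dist_i$ with closed balls $\BB_i$. We omit pullbacks from the notation. Let $X^\circ\subseteq X$ be the complement of the images of the centers, viewed as an open set in each $X_i$. Put
\[
\ell_i:=\log|I_{Z_i}|=\log\dist_i(\cdot,Z_i)+O(1),\qquad \rho_i:=-1+\ell_0+\cdots+\ell_{i-1},
\]
with the conventions $Z_k=Y$ and $\ell_k=-\infty$. There is a constant $A_0$ so that for $i<k$,
\begin{equation}\label{eq blowup}
\omega_{i+1}\leq A_0(A_0\omega_i+dd^c\ell_i)\quad\text{on }X_i\setminus Z_i.
\end{equation}
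The blowup is locally the closure of the graph of the map to projective space given by generators of $I_{Z_i}$. Hence $\dist_{i+1}(x,x')\leq Ce^{-\ell_i(x)}\dist_i(x,x')$ whenever $\dist_i(x,x')\leq e^{\ell_i(x)}/C$. Iterating, for $B\gg0$,
\begin{equation}\label{eq balls}
\BB(x,e^{2\tau})\text{ lies in the image of }\BB_i(x,e^\tau)\quad\text{if }x\in X^\circ\text{ and }\tau<B\rho_i(x).
\end{equation}

\subsection{Majorants}
\begin{definition}
An \emph{$\eps$-majorant} of a $\theta$-psh function $\varphi$ is a $(\theta+\eps\omega)$-psh function $u$ with $\varphi\leq u\leq\varphi^{[\eps]}$.
\end{definition}

We use Demailly's theorem in the following form. It is contained in \cite[Proposition 3.7]{Dem92} and its proof, where $e^{m\psi}$ is obtained by patching local Bergman kernels with a partition of unity.

\begin{theorem}[Demailly]\label{thm demailly}
On a compact complex manifold, every $\theta$-psh function has, for every $\eps>0$, an $\eps$-majorant $\psi$ with analytic singularities so that $e^{m\psi}$ is Lipschitz for some $m>0$.
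\end{theorem}

\begin{lemma}\label{lemma majorants}
Let $\varphi$ be $\theta$-psh on $X$ and let $u$ be an $\eps$-majorant of $\varphi$. There is a constant $C$, depending only on $\varphi$ and $\theta$, so that:
\begin{enumerate}
\item $M_\varphi(x,\tau)\geq-C(1-\tau)$ for all $x\in X$ and $\tau\leq0$;
\item if $u\leq0$ and $0<t<1$, then $(1-t)u$ is an $(\eps+Ct)$-majorant of $\varphi$;
\item an $\eps'$-majorant of $u$ is a $2(\eps+\eps')$-majorant of $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a chart of $Y$, the supremum of a psh function over a ball is finite, continuous in the center, and convex in the logarithm of the radius. With (F3) and compactness this proves (1) on $Y$, and hence on $X$ because $\pi$ is Lipschitz. Statement (2) follows from (1). Statement (3) follows from $M_u(x,\tau-1)\leq M_\varphi(x,\tau)+\eps(2-\tau)$.
\end{proof}

\subsection{Functions of a Point and a Scale}
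\begin{definition}
Let $V$ be a complex manifold and $\kappa\geq0$ a $(1,1)$-form. A function $F$ on an open subset of $V\times\RR$ is \emph{$(\theta,\kappa)$-psh} if for every locally defined smooth function $h$ on $V$ with $dd^ch\geq\kappa$, the function $(x,w)\mapsto F(x,\Rea w+h(x))$ is $\theta$-psh where it is defined.
\end{definition}

This is a local condition. It is preserved by maxima, by convex combinations, and by the substitution $\tau\mapsto Q\tau$ for $Q\geq1$.

\begin{lemma}[Kiselman's Minimum Principle]\label{lemma kiselman}
Let $V$ be a complex space, $h$ a smooth psh function, $c>0$, and $F$ a function on $V\times(-\infty,t)$ so that $F(x,\Rea w+h(x))$ is psh. Then $ch+\inf_{\tau<t}(F(\cdot,\tau)-c\tau)$ is upper semicontinuous, and is subharmonic or $-\infty$ on every holomorphic disc.
\end{lemma}

\begin{proof}
The function is $\inf_w\big(F(x,\Rea w+h(x))-c\Rea w\big)$. Over a disc, the domain $\{\Rea w+h<t\}$ is pseudoconvex, so \cite{Kis78} applies.
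\end{proof}

Near a permissible center, balls that reach the center behave as they do on a manifold.

\begin{lemma}\label{lemma sweep}
Let $0\leq i\leq k$. There are constants $A,C,\tau_0$, and compact sets $S(x,\tau)$ defined for $x\in X_i$ and $\ell_i(x)<\tau<\tau_0$, so that
\[
\BB_i(x,e^\tau)\subseteq S(x,\tau)\subseteq\BB_i(x,Ce^\tau)
\]
and the following holds. If $v$ is psh on an open set $V\subseteq X_i$, then $\sup_{S(x,\tau)}v$ is $(0,A\omega_i)$-psh on the set of such $(x,\tau)$ with $x$ a smooth point and $\BB_i(x,Ce^\tau)\subseteq V$.
\end{lemma}

\begin{proof}
Let $z\in Z_i$ and $b=\dim_zZ_i$. By normal flatness, the fiber cone of $I_{Z_i}$ at $z$ has dimension $n-b$. So $I_{Z_i}$ has a reduction generated by an $(n-b)$-tuple $p''$, \cite{NR54}, and $|p''|$ is comparable to $\dist_i(\cdot,Z_i)$ near $z$. Let $p'$ be a $b$-tuple of holomorphic functions restricting to coordinates on $Z_i$. Then $p=(p',p'')$ is a finite map from a neighborhood of $z$ onto a ball of $\CC^n$. The tuple $p'$ also defines a holomorphic retraction onto $Z_i$, which moves a point by at most a constant times its distance to $Z_i$. Therefore
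\[
\dist_i(x,x')\leq C\big(|p(x)-p(x')|+\dist_i(x,Z_i)\big).
\]
When $i=k$, the map $p$ is just a coordinate chart.

Choose finitely many such maps $p_\alpha$ on open sets $V_\alpha$. Choose $V'_\alpha\Subset V_\alpha$ and smooth functions $0\leq\xi_\alpha\leq1$ compactly supported in $V'_\alpha$, so that the interiors of the sets $\{\xi_\alpha=1\}$ cover $Z_i$. For $x\in V'_\alpha$ let
\[
S_\alpha(x,t)=\{x'\in V_\alpha\mid |p_\alpha(x')-p_\alpha(x)|\leq e^t\}.
\]
There is $C_1>1$ so that $\BB_i(x,e^t/C_1)\subseteq S_\alpha(x,t)\subseteq\BB_i(x,C_1e^t)$ whenever $\ell_i(x)<t\ll0$. Define
\[
S(x,\tau)=\bigcup_{\alpha:\ x\in V'_\alpha}S_\alpha\big(x,\tau+2\xi_\alpha(x)\log C_1\big).
\]
A term with $\xi_\alpha(x)=0$ is contained in any term with $\xi_\beta(x)=1$. So $\sup_Sv$ is locally the maximum of a fixed finite set of the corresponding suprema.

By (F2), $\sup_{S_\alpha(x,t)}v$ is the supremum of a psh function on $\CC^n$ over the ball of radius $e^t$ about $p_\alpha(x)$. It is continuous, psh in $(x,w)$ for $t=\Rea w$, and nondecreasing in $t$. It thus stays psh when $t$ is replaced by a smooth psh function of $(x,w)$. Take $A$ with $A\omega_i+2(\log C_1)\,dd^c\xi_\alpha\geq0$ for all $\alpha$.
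\end{proof}

\section{A Uniform Chevalley Lemma for Plurisubharmonic Functions}\label{section chevalley}

We prove Main Theorem~\ref{main chevalley} by moving lower bounds along curves in the fibers of $\pi$. These curves may degenerate, so we need estimates that are insensitive to degeneration. Let $\Delta_r\subseteq\CC$ be the disc of radius $r$.

\begin{lemma}\label{lemma means}
Let $\Sigma$ be a compact connected Riemann surface, $\beta\geq0$ a smooth $(1,1)$-form, and $g$ a $\beta$-subharmonic function. Let $\Delta_1\subseteq\Sigma$ be a holomorphically embedded disc, and let $\mu,\mu'$ be smooth probability measures supported in $\overline\Delta_{1/2}$. Then $|\int g\,d(\mu-\mu')|\leq C\int_\Sigma\beta$, where $C$ depends only on a bound for the densities of $\mu$ and $\mu'$.
\end{lemma}

\begin{proof}
Solve $dd^cf=\mu-\mu'$ on $\Sigma$. The Dirichlet energy $\mathcal E$ of $f$ equals $-\int f\,d(\mu-\mu')$, which is at most $C\sqrt{\mathcal E}$ by the Poincar\'e inequality on $\Delta_1$. So $\mathcal E$ is bounded, and interior estimates bound the oscillation of $f$ on $\overline\Delta_{1/2}$. By the maximum principle, this is its oscillation on $\Sigma$. Finally,
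\[
\int g\,d(\mu-\mu')=\int f\,(\beta+dd^cg)-\int f\,\beta,
\]
and the two measures on the right are positive with the same mass.
\end{proof}

\begin{lemma}\label{lemma chains}
Given $N$ and $D$, there is $L\in\mathbb N$ with the following property. Let $\Gamma\subseteq\PP^N$ be an irreducible curve of degree at most $D$, let $y,y'\in\Gamma$, and let $0<r<1/2$. There are points $y=y_0,\ldots,y_L=y'$ of $\Gamma$ so that for all $j<L$ and all $\omega_{\FS}$-psh functions $g$ on $\Gamma$,
\begin{equation}\label{eq link}
\sup\{g(z)\mid z\in\Gamma,\ \dist(z,y_{j+1})\leq Lr\}\geq g(y_j)-L|\log r|.
\end{equation}
\end{lemma}

\begin{proof}
Let $f:\Sigma\to\Gamma$ be the normalization, a stable map of bounded genus and degree. The moduli space of such stable maps is compact, \cite{FP97}. Hence all the maps $f$ occur over compact subsets of the bases of finitely many proper flat families of maps from nodal curves to $\PP^N$. Locally such a family is a product with a disc, or has the form $\{z_1z_2=t\}$ with $t$ a function on the base. In the second case, split each fiber into the halves $|z_1|\geq|z_2|$ and $|z_2|\geq|z_1|$.

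It follows that $\Sigma$ is covered by a bounded number of pieces $\{a\leq|z|\leq1\}$ with $0\leq a\leq1/2$. On each piece the coordinate $z$ extends to $\{a/3<|z|<3\}$, and $f$ is Lipschitz in $z$ with a uniform constant. Since $\Sigma$ is connected, it is enough to link the images of two points $z,z'$ of one piece.

Inequality \eqref{eq link} is trivial for points at distance at most $Lr$. We may thus move $z$ and $z'$ by at most $r$ and assume $|z|,|z'|\geq\max\{a,r\}$. Use the coordinate $\zeta=\log z$. Unit discs centered in $\{\max\{a,r\}\leq|z|\leq1\}$ embed in $\Sigma$, and $f^*\omega_{\FS}$ has bounded density on them. Let $m(\zeta)$ be the mean of $g\circ f$ against a fixed radial bump of radius $1/4$ centered at $\zeta$.

The sub-mean value inequality gives $m(\zeta)\geq g(f(z))-C$. One reaches $\zeta'=\log z'$ from $\zeta$ in $O(|\log r|)$ steps of length at most $1/4$. So $m(\zeta')\geq m(\zeta)-C|\log r|$ by Lemma~\ref{lemma means}. The measure $f^*\omega_{\FS}+dd^c(g\circ f)$ has bounded mass. By Jensen's formula, the mean of $g\circ f$ on the circle of radius $r$ about $\zeta'$ is at least $m(\zeta')-C|\log r|$. This proves \eqref{eq link}.
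\end{proof}

\begin{lemma}\label{lemma three circles}
There are constants $C_0$ and $t_0<0$ so that if $s\leq t\leq t_0$ and $v\leq0$ is psh near $\BB_k(y,e^{t/4})\subseteq Y$, then $M^Y_v(y,s)\geq C_0\,(s/t)\,M^Y_v(y,t/2)$.
\end{lemma}

\begin{proof}
In one of finitely many charts, the supremum of $v$ over the coordinate ball of radius $e^\sigma$ about $y$ is convex in $\sigma$ and is nonpositive at $\sigma=t/3$. Coordinate balls and metric balls are comparable up to a bounded shift of $\sigma$. Apply convexity at $s-O(1)<t/2+O(1)<t/3$.
\end{proof}

\begin{proposition}\label{prop fibers}
There are constants $C$ and $t_0<0$ so that if $t\leq t_0$, $y,y'\in\pi^{-1}(x)$, and $v\leq0$ is psh near $\BB(x,e^{t/5})$, then $M_v^Y(y',t)\geq C\,M^Y_v(y,t)$.
\end{proposition}

\begin{proof}
Over each member of a finite open cover of $X$, the space $Y$ is defined in a product with $\PP^N$ by finitely many homogeneous polynomials. After shrinking the cover, the metrics of $Y$ and $\PP^N$ are uniformly comparable on the fibers. By B\'ezout's theorem, the number and the degrees of the irreducible components of a fiber are bounded. The fibers are connected because $X$ is normal.

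Two points of an irreducible projective variety lie on a line contained in it, or else on a one-dimensional linear section. Such a section is connected, \cite{FH79}. So $y$ and $y'$ are joined in $\pi^{-1}(x)$ by a bounded number of irreducible curves of bounded degree. By Lemma~\ref{lemma chains} with $r=e^t$, we may assume that $y$ and $y'$ are consecutive points of a chain \eqref{eq link} on one such curve $\Gamma$.

Let $a>-M^Y_v(y,t)$ and put $c=C_0a/|t|$. With the sets of Lemma~\ref{lemma sweep} for $i=k$, define near $\Gamma$
\[
F(z,s)=\sup_{S(z,s)}v\circ\pi,\qquad g(z)=\inf_{s<t}\big(F(z,s)-cs\big).
\]
Lemma~\ref{lemma three circles} gives $F(y,s)\geq cs$ for $s<t$, so $g(y)\geq0$. By Lemma~\ref{lemma kiselman}, $g|_\Gamma$ is $A'c\,\omega_{\FS}$-psh for a uniform constant $A'$. By \eqref{eq link} there is $z\in\Gamma$ within $C_1e^t$ of $y'$ with $g(z)\geq-C_1c|t|$. Hence, for $t\ll0$,
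\[
M^Y_v(y',t/2)\geq F(z,t-1)\geq g(z)+c(t-1)\geq-C_2a.
\]
By Lemma~\ref{lemma three circles}, $M^Y_v(y',t)\geq-C_0C_2a$. All the constants are uniform. Let $a$ decrease to $-M_v^Y(y,t)$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main chevalley}]
By the \L ojasiewicz inequality on $Y\times Y$, there is $0<\alpha\leq1$ so that
\begin{equation}\label{eq loj}
\dist\big((y,y'),Y\times_XY\big)\leq C\dist(\pi(y),\pi(y'))^\alpha.
\end{equation}
Set $K_0=12/\alpha$, $t=\alpha\tau/2$, and $x=\pi(y)$. Let $x'\in\BB(x,e^\tau)$ and $y'\in\pi^{-1}(x')$. For $\tau\ll0$ there are points $y_1,y_1'$ in one fiber $\pi^{-1}(x_1)$, within $e^t$ of $y,y'$ respectively. Also $\BB(x_1,e^{t/5})\subseteq\BB(x,e^{\tau/K_0})$. Therefore
\begin{align*}
M_v^Y(y,K\tau)&\geq C_0\tfrac{2K}{\alpha}\,M^Y_v(y,t/2)&&\text{by Lemma~\ref{lemma three circles}}\\
&\geq C_0\tfrac{2K}{\alpha}\,M^Y_v(y_1,t)\\
&\geq CC_0\tfrac{2K}{\alpha}\,M^Y_v(y_1',t)&&\text{by Proposition~\ref{prop fibers}}\\
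&\geq CC_0\tfrac{2K}{\alpha}\,v(x').
\end{align*}
Take the supremum over $x'$.
\end{proof}

\begin{corollary}\label{cor three balls}
Let $\varphi$ be $\theta$-psh on $X$ and $K\geq1$. There is $C\geq1$ so that for every $\eta>0$ and all sufficiently negative $\tau$, uniformly in $y\in Y$ and $x=\pi(y)$,
\[
M_\varphi(x,\tau/K_0)-M^Y_\varphi(y,K\tau)\leq C\big(M_\varphi(x,\tau/K_0)-M_\varphi(x,\tau)\big)+\eta.
\]
The same holds with $M_\varphi(x,K\tau)$ in place of $M^Y_\varphi(y,K\tau)$.
\end{corollary}

\begin{proof}
Take finitely many local smooth functions $q$ with $dd^cq\geq\theta$. Apply Main Theorem~\ref{main chevalley} to $\varphi+q$ minus its supremum on $\BB(x,2e^{\tau/K_0})$, or equally, since the proof only uses the sign of $v$ on the closed ball, minus its supremum on $\BB(x,e^{\tau/K_0})$. The oscillation of $q$ on that ball tends to $0$ uniformly. For the last statement, use $M^Y_\varphi(y,2K\tau)\leq M_\varphi(x,K\tau)$.
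\end{proof}

\section{Multipliers and the Linear Comparison of Scales}\label{section multipliers}

In this section $\varphi\leq0$ is a fixed $\theta$-psh function on $X$ and $M=M_\varphi$. The first lemma solves our problem near one stratum, for radii smaller than a multiplier $e^{B\rho_i}$ that vanishes on the earlier centers. It corresponds to Polstra's multiplier for a prime of the singular locus.

\begin{lemma}\label{lemma multiplier}
Let $0\leq i\leq k$ and $\eps,\eta>0$. There are constants $A,B$ and a $(\theta+\eps\omega,A\omega_i)$-psh function $F$ on $\{(x,\tau)\in X^\circ\times\RR\mid\ell_i(x)<\tau<B\rho_i(x)\}$ so that
\[
M(x,2\tau)-\eta\leq F(x,\tau)\leq M(x,\tau/2)+\eta.
\]
\end{lemma}

\begin{proof}
Cover $X$ by finitely many open sets $U_\beta$ with smooth functions $q_\beta$, defined near $\overline U_\beta$, so that $\theta\leq dd^cq_\beta\leq\theta+\frac\eps2\omega$. Choose smooth $0\leq\xi_\beta\leq1$ compactly supported in $U_\beta$ so that the interiors of the sets $\{\xi_\beta=1\}$ cover $X$. Choose $0<t\leq\eta/2$ with $t\,dd^c\xi_\beta\geq-\frac\eps2\omega$ for all $\beta$. With the sets of Lemma~\ref{lemma sweep}, define
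\[
F(x,\tau)=\max_{\beta:\ x\in U_\beta}\Big(\sup_{S(x,\tau)}(\varphi+q_\beta)-q_\beta(x)+t\xi_\beta(x)\Big).
\]
Each term is $(\theta+\eps\omega,A\omega_i)$-psh. For $B\gg0$, the $\beta$th term is within $t/3$ of $\sup_{S(x,\tau)}\varphi+t\xi_\beta(x)$. Terms with $\xi_\beta(x)=0$ therefore never achieve the maximum, and $F$ is $(\theta+\eps\omega,A\omega_i)$-psh. By \eqref{eq balls}, $M(x,2\tau)\leq\sup_{S(x,\tau)}\varphi\leq M(x,\tau/2)$ for $B\gg0$.
\end{proof}

The next theorem removes the centers one at a time. It is the core of the article.

\begin{theorem}\label{thm scales}
Let $0\leq i\leq k$ and $0<\eps<1$. There are constants $A,B,K\geq1$ and a $(\theta+\eps\omega,A\omega_i)$-psh function $\Phi_i$ on $\{(x,\tau)\in X^\circ\times\RR\mid\tau<B\rho_i(x)\}$ so that
\[
M(x,K\tau)\leq\Phi_i(x,\tau)\leq(1-\e\ps)M(x,\tau)+\eps.
\]
\end{theorem}

\begin{proof}
We use descending induction on $i$. For $i=k$, take $\Phi_k(x,\tau)=F(x,2\tau)+\eta$, with $F$ from Lemma~\ref{lemma multiplier} and $\eta=\eps/2$. Let $i<k$. It suffices to prove the statement with $\eps$ replaced by a fixed multiple of $\eps$. We suppress $x$ from the notation and write $\ell=\ell_i(x)$.

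\emph{The function away from $Z_i$.} For $\tau<\rho_i$, set $G(\tau)=\Phi_{i+1}(B'(\tau+\ell))$. If $B'$ is large, then $G$ is defined because $\rho_{i+1}=\rho_i+\ell$, and $G$ is $(\theta+\eps\omega,A_0\omega_i)$-psh by \eqref{eq blowup}. For some $K_1\geq1$,
\begin{equation}\label{eq outer}
M(K_1(\tau+\ell))\leq G(\tau)\leq(1-\eps)M(\tau)+\eps.
\end{equation}
The lower bound degenerates as $x$ approaches $Z_i$, and this is what must be repaired.

\emph{Choice of constants.} Let $C$ be the constant of Corollary~\ref{cor three balls} for $K=6K_1$. Choose an integer $J\geq C/\eps$ and put $\eta=\eps/(4J)$. Let $F$ be given by Lemma~\ref{lemma multiplier}. Enlarge $B$ so that Corollary~\ref{cor three balls} holds with error $\eta$ at all scales below $-B$. For $0\leq j\leq J$ set
\[
w_j=\eps+(1-\eps)\frac jJ,\qquad\tau_j=(4K_0)^j\tau.
\]
Let $\Omega_0=\{\tau<B\rho_i\}$, and let $\Omega_j=\Omega_0\cap\{\ell<\tau_j\}$ for $j\geq1$. These open sets decrease with $j$. On $\Omega_j$ define $H_j$ by
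\[
H_0=(1-w_0)G(\tau),\qquad H_j=w_jF(\tau_j)+(1-w_j)G(\tau)-3j\eta\quad(j\geq1).
\]
Each $H_j$ is $(\theta+C'\eps\omega,A\omega_i)$-psh for some $A$, where $C'$ depends only on $\theta$. Let $\Phi$ be the pointwise maximum of those $H_j$ that are defined.

\emph{Gluing.} We claim that $H_j\leq H_{j-1}$ wherever $2\tau_j<\ell<\tau_j$. Put $S=M(\tau_j/(2K_0))=M(2\tau_{j-1})$. On this region,
\begin{align*}
G(\tau)&\geq M(3K_1\tau_j)&&\text{by \eqref{eq outer},}\\
F(\tau_j)&\leq M(\tau_j/2)+\eta&&\text{by Lemma~\ref{lemma multiplier},}\\
F(\tau_{j-1})&\geq S-\eta&&\text{by Lemma~\ref{lemma multiplier}, if }j\geq2.
\end{align*}
If $j=1$, the place of $F(\tau_0)$ in $H_0$ is taken by $0$, which is also at least $S$. Consequently,
\begin{align*}
H_{j-1}-H_j&\geq w_j\big(S-M(\tau_j/2)\big)-(w_j-w_{j-1})\big(S-M(3K_1\tau_j)\big)+\eta\\
&\geq(w_j-C/J)\big(S-M(\tau_j/2)\big)\qquad\text{by Corollary~\ref{cor three balls}}\\
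&\geq0.
\end{align*}
So $H_j$ can be dropped near the boundary of $\Omega_j$ in $\Omega_0$, and $\Phi$ is $(\theta+C'\eps\omega,A\omega_i)$-psh on $\Omega_0$.

\emph{Bounds.} Each $H_j$ is at most $(1-2\eps)M(\tau)+\eps$. If $\ell<\tau_J$, then $\Phi\geq H_J\geq M(2\tau_J)-\eps$. If $\ell\geq\tau_J$, then $\Phi\geq H_0\geq M(2K_1\tau_J)$ by \eqref{eq outer} and $M\leq0$. Take $\Phi_i=\Phi+\eps$ and $K=2K_1(4K_0)^J$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main attenuation}]
We may assume $\varphi\leq0$, and may again lose a fixed multiple of $\eps$. Let $\Phi_0$ be the function on $X^\circ\times(-\infty,-B)$ given by Theorem~\ref{thm scales}. Extend it by upper limits to a function $\Phi$ on $X\times(-\infty,-B)$. Then
\[
M(x,K\tau-1)\leq\Phi(x,\tau)\leq(1-\eps)M(x,\tau+1)+\eps.
\]
Near a point of $X$, choose smooth $h,q$ with $A\omega\leq dd^ch\leq2A\omega$ and $\theta+\eps\omega\leq dd^cq\leq\theta+2\eps\omega$. The function $q(x)+\Phi(x,\Rea w+h(x))$ is psh, by (F1) and the normality of $X\times\CC$. Fix $b>0$ with $2Ab\leq\eps$ and $(B+1)b\leq\eps$, and set
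\[
u(x)=\inf_{\tau<-B}\big(\Phi(x,\tau)-b\tau\big).
\]
Since $1-(K\tau-1)\leq(K+2)|\tau|$, we have $u\geq\varphi^{[c]}$ with $c=b/(K+2)$. By Lemma~\ref{lemma kiselman}, $u$ is $(\theta+3\eps\omega)$-psh. For $\tau\leq0$, evaluate the infimum at $\tau-B-1$ and use Lemma~\ref{lemma majorants} (1):
\[
u(x)\leq(1-\eps)M(x,\tau)+\eps+b(B+1-\tau)\leq M(x,\tau)+C\eps(1-\tau).\qedhere
\]
\end{proof}

\section{Analytic Singularities}\label{section analytic}

Main Theorem~\ref{main attenuation} lets us replace $\varphi$ by a function with at most logarithmic poles along an analytic set. We first show how to approximate such functions.

Fix a nowhere dense analytic set $W\subseteq X$, possibly empty. Let $W_i\subseteq X_i$ be its preimage and $\lambda=\log|I_W|\leq-1$. Since $e^\lambda$ is Lipschitz, for $K\gg0$ and $x\notin W$,
\begin{equation}\label{eq lambda}
\dist(x,x')\leq e^{K\lambda(x)}\quad\Longrightarrow\quad|\lambda(x')-\lambda(x)|\leq1/2.
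\end{equation}

\subsection{Tame Functions}
\begin{definition}
A function $U$ on $X$ is \emph{$\delta$-tame} if there are constants $N,K$ so that $N\lambda\leq U\leq0$, and $|U(x')-U(x)|\leq\delta|\lambda(x)|$ whenever $x\notin W$ and $\dist(x,x')\leq e^{K\lambda(x)}$.
\end{definition}

\begin{lemma}\label{lemma tame}
Let $u$ be $\theta$-psh with $N\lambda\leq u\leq-1$, and let $0<\delta<1$. Then $u$ has a $\delta$-majorant that is $5\delta$-tame.
\end{lemma}

\begin{proof}
Let $x\notin W$. If $\eps\leq\delta/(1+K)$, then $u^{[\eps]}(x)\leq M_u(x,K\lambda(x))+\delta|\lambda(x)|$. For every $c>0$ we have $u^{[c]}(x)\geq M_u(x,N\lambda(x)/c)$, because $M_u(x,\tau)-c\tau\geq0$ when $\tau\leq N\lambda(x)/c$.

Fix an integer $J\geq N/\delta$ and a large $K_1$. Applying Main Theorem~\ref{main attenuation} to $u$ repeatedly, we find $\delta$-majorants $u_1,\ldots,u_J$ of $u$ and constants $K_{j+1}\geq4K_j$ so that
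\[
M_u(x,K_{j+1}\lambda(x))\leq u_j(x)\leq M_u(x,4K_j\lambda(x))+\delta|\lambda(x)|.
\]
Their average $U$ is a $\delta$-majorant of $u$, and $N\lambda\leq U\leq0$.

Suppose $\dist(x,x')\leq e^{4K_{J+1}\lambda(x)}$. By \eqref{eq lambda}, $\BB(x',e^{4K_j\lambda(x')})\subseteq\BB(x,e^{K_j\lambda(x)})$. Hence $u_j(x')\leq u_{j-1}(x)+2\delta|\lambda(x)|$ for $j\geq2$. Also $u_1(x')\leq0\leq u_J(x)+N|\lambda(x)|$. Summing gives $U(x')-U(x)\leq3\delta|\lambda(x)|$. If $\dist(x,x')\leq e^{8K_{J+1}\lambda(x)}$, then \eqref{eq lambda} allows us to exchange $x$ and $x'$, and $|U(x')-U(x)|\leq5\delta|\lambda(x)|$.
\end{proof}

Let $\LL_i$ be the set of functions on $X_i\setminus W_i$ of the form $\frac1m(\log|\fa|-\log|\fb|)+O(1)$, where $m\geq1$ is an integer and $\fa,\fb$ are coherent ideals of $X_i$ with zero sets in $W_i$. Products and sums of ideals show that $\LL_i$ is a $\QQ$-vector space closed under maxima. Its elements are $O(|\lambda|)$ by the Nullstellensatz. If $i<k$, it contains $\max\{\ell_i,s\lambda\}$ for every rational $s>0$. We say that a function \emph{belongs to $\LL_i$ on a subset} if it agrees there with an element of $\LL_i$.

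\begin{lemma}\label{lemma lattice}
\
\begin{enumerate}
\item If $s>0$, every element of $\LL_{i+1}$ belongs to $\LL_i$ on $\{\ell_i\geq s\lambda\}$.
\item Let $s>s'>0$ be rational and $T\subseteq X_i\setminus W_i$. If $f$ belongs to $\LL_i$ on $T\cap\{\ell_i\geq s\lambda\}$ and on $T\cap\{\ell_i\leq s'\lambda\}$, then $f$ belongs to $\LL_i$ on $T$.
\item Let $\psi\in\LL_0$ be $\theta$-psh on $X$ and smooth outside $W$. There is an ideal $\fc$ with zero set $W$ so that $\psi+t\log|\fc|$ has analytic singularities for every rational $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\fa$ be an ideal of $X_{i+1}$ with zero set in $W_{i+1}$. The sheaf $I_{Z_i}\OO_{X_{i+1}}$ is relatively ample. So for $m\gg0$ there is an ideal $\fa'\subseteq I_{Z_i}^m$ with $\fa'\OO_{X_{i+1}}=I_{Z_i}^m\fa$. On $\{\ell_i\geq s\lambda\}$, both $\ell_i$ and $\log|\fa'|$ are $O(|\lambda|)$. Adding a large power of $I_W$ to $I_{Z_i}$ and to $\fa'$ changes these functions there only by $O(1)$.

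(2) Let $f_1,f_2\in\LL_i$ agree with $f$ on the two sets, and let $g=\max\{\ell_i,s\lambda\}-\frac{s+s'}2\lambda$. For a large integer $L$,
\[
f=\max\big\{f_1+L\min\{g,0\},\ f_2-L\max\{g,0\}\big\}\quad\text{on }T.
\]

(3) Write $\psi=\frac1m(\log|\fa|-\log|\fb|)+O(1)$ with $\fa,\fb\subseteq I_W$, and put $\fc=\fa\fb$. Let $\mu:X'\to X$ be the normalized blowup of $\fc$, on which $\fa$ and $\fb$ define Cartier divisors $D_1$ and $D_2$. The divisor $D=D_1-D_2$ is effective because $\psi$ is bounded above.

If $g$ is a local equation of $D$, then $m\psi-\log|g|$ extends by (F1) to a locally bounded $m\mu^*\theta$-psh function. These functions are the weights of a metric on $\OO(-D)$ that is semipositive on each curve contracted by $\mu$. So $-D$ is nef on the fibers. As $-(D_1+D_2)$ is $\mu$-ample, the divisor $-D_t:=-\frac1mD-t(D_1+D_2)$ is ample on each fiber, hence $\mu$-ample.

Take $l$ so that $\OO(-lD_t)$ is a relatively generated line bundle, and let $\fd=\mu_*\OO(-lD_t)$. This is an ideal of $\OO_X$ by normality, its zero set is $W$, and $\psi+t\log|\fc|=\frac1l\log|\fd|+O(1)$.
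\end{proof}

\begin{proposition}\label{prop tame approximation}
There is a constant $C$, depending only on $X$, $\omega$, and $\lambda$, with the following property. If $\delta>0$ is rational and $U$ is $\theta$-psh and $\delta$-tame, then there is a $(\theta+C\delta\omega)$-psh function $\psi$ with analytic singularities so that $U+C\delta\lambda\leq\psi\leq U$.
\end{proposition}

\begin{proof}
We prove the following by descending induction on $i$.

\smallskip
\noindent\textbf{Claim.} \emph{There is $C_i\in\mathbb N$, depending only on $X,\omega,\lambda$, so that for every $\eta>0$ there is a smooth $(\theta+C_i\delta\omega+\eta\omega_i)$-psh function $u_i\in\LL_i$ on $X_i\setminus W_i$ with $|u_i-U|\leq C_i\delta|\lambda|$.}
\smallskip

Let $Z$ be the union of the components of $Z_i$ that are not contained in $W_i$. Apply Theorem~\ref{thm demailly} to $U|_Z$ with a small $\eps$, and evaluate the upper bound at $\tau=K\lambda$ for a fixed large $K$. By tameness, we get a $(\theta+\frac\eta3\omega_i)$-psh function $\chi=a\log|\fa|+O(1)$ on $Z$, smooth outside $W_i$, with $e^{m\chi}$ Lipschitz and
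\[
N\lambda\leq U\leq\chi\leq U+2\delta|\lambda|\quad\text{on }Z\setminus W_i.
\]
For $i=k$ this proves the claim. Let $i<k$.

\emph{Extension to a tube.} Let $T=\{\ell_i<K\lambda\}\subseteq X_i\setminus W_i$, with $K$ a large integer. Since $e^\lambda$ is Lipschitz and vanishes on $W_i$, each $x\in T$ is at distance $O(e^{K\lambda(x)})$ from $Z$. Cover $Z$ by finitely many open sets with holomorphic retractions $r_\alpha$ onto $Z$ and smooth functions $q_\alpha$ satisfying $\theta+\frac\eta3\omega_i\leq dd^cq_\alpha\leq\theta+\frac{2\eta}3\omega_i$. The functions
\[
\chi_\alpha=(\chi+q_\alpha)\circ r_\alpha-q_\alpha
\]
are $(\theta+\frac{2\eta}3\omega_i)$-psh. Because $e^{m\chi}$ is Lipschitz and $\chi\geq N\lambda$, their differences tend to $0$ uniformly on $T$ as $K\to\infty$.

Add small cutoff functions as in Lemma~\ref{lemma multiplier} and take a regularized maximum. For $K\gg0$ this gives a smooth $(\theta+\eta\omega_i)$-psh function $\widetilde\chi$ on $T$, and $|\widetilde\chi-U|\leq5\delta|\lambda|$ by tameness and \eqref{eq lambda}. Let $\fb$ be the sum of a large power of $I_W$ and the preimage of $\fa$ under $\OO_{X_i}\to\OO_Z$. Since $\log|\fa|=O(|\lambda|)$, we have $\widetilde\chi=a\log|\fb|+O(1)$ on $T$ for $K\gg0$. Fix such a $K$.

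\emph{Gluing.} Choose a rational $b>0$ with $bA_0\leq\eta$ and $3bK\leq\delta$. Let $u_{i+1}$ be given by the claim with $b/A_0$ in place of $\eta$. Put
\[
g=u_{i+1}+b\ell_i,\qquad f=\widetilde\chi+(C_{i+1}+7)\delta\lambda.
\]
By \eqref{eq blowup}, $g$ is $(\theta+C_{i+1}\delta\omega+\eta\omega_i)$-psh outside $Z_i\cup W_i$. We have $g\leq U+C_{i+1}\delta|\lambda|$ there, and $g\geq U-(C_{i+1}+1)\delta|\lambda|$ where $\ell_i\geq3K\lambda$. Hence $f\leq g-\delta$ on $\{3K\lambda\leq\ell_i<K\lambda\}$. For a large integer $K'$, we also have $g\leq f-\delta$ on $\{\ell_i\leq K'\lambda\}$.

Define $u_i$ to be a regularized maximum of $f$ and $g$ on $T$, with margin $\delta$, and to be $g$ outside $T$. It equals $f$ near $Z_i\setminus W_i$ and equals $g$ near the boundary of $T$, so it is smooth on $X_i\setminus W_i$. The required bounds hold for a constant $C_i$ determined by $C_{i+1}$ and a lower bound for $dd^c\lambda$. Up to $O(1)$, the function $u_i$ equals $g$, $\max\{f,g\}$, and $f$ on the respective sets
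\[
\{\ell_i\geq3K\lambda\},\qquad\{2K'\lambda\leq\ell_i\leq2K\lambda\},\qquad\{\ell_i\leq K'\lambda\}.
\]
So $u_i\in\LL_i$ by Lemma~\ref{lemma lattice} (1) and (2). This proves the claim.

\smallskip
Take $i=0$ and $\eta=\delta$. The function $u_0+C_0\delta\lambda$, with $C_0$ as in the claim, lies between $U+2C_0\delta\lambda$ and $U\leq0$. It extends to $X$ by (F1), and so do these inequalities. Finish by applying Lemma~\ref{lemma lattice} (3) with $t$ small.
\end{proof}

\subsection{Proof of Main Theorem~\ref{main approximation}}

\begin{theorem}\label{thm majorant}
Every $\theta$-psh function $\varphi$ on $X$ has, for every $\eps>0$, an $\eps$-majorant with analytic singularities.
\end{theorem}

\begin{proof}
Assume $\varphi\leq-2$ and $\eps<1$. By Main Theorem~\ref{main attenuation}, $\varphi$ has an $\eps$-majorant $u\geq\varphi^{[c]}$, and $u\leq-1$. Let $\chi$ be a $c$-majorant of $\varphi\circ\pi$ on $Y$ given by Theorem~\ref{thm demailly}. Let $W\subseteq X$ be the image of its polar set. Since $\pi$ is Lipschitz, $\chi\leq\varphi^{[c]}\circ\pi+O(1)$. The Nullstellensatz then gives $N$ with $N\lambda\leq u$.

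We also need that $\varphi$ has logarithmic poles along all of $W$. There is $a>0$ so that $M^Y_\varphi(y,\tau)\leq a\tau+O(1)$, uniformly over the poles $y$ of $\chi$. By Corollary~\ref{cor three balls} and $\varphi\leq0$, we have $M^Y_\varphi(y,\tau)\geq CM_\varphi(\pi(y),\tau)-1$ for $\tau\ll0$. So if $W\neq\emptyset$, then $\varphi\leq\frac aC\log\dist(\cdot,W)+O(1)$. By the \L ojasiewicz inequality and $\varphi\leq-2$, there is $\alpha>0$ with
\[
\varphi\leq\alpha\lambda.
\]
This is trivially true if $W=\emptyset$.

Let $0<\delta\leq\eps$ be rational. Lemma~\ref{lemma tame} gives a $5\delta$-tame $\delta$-majorant $U$ of $u$. It is a $4\eps$-majorant of $\varphi$ by Lemma~\ref{lemma majorants} (3). Proposition~\ref{prop tame approximation} gives a $(\theta+(4\eps+C\delta)\omega)$-psh function $\psi$ with analytic singularities so that
\[
U\geq\psi\geq U+C\delta\lambda\geq(1+C\delta/\alpha)\varphi.
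\]
Here $C$ and $\alpha$ do not depend on $\delta$, and we may take them rational. Thus $\psi/(1+C\delta/\alpha)$ has analytic singularities and dominates $\varphi$. By Lemma~\ref{lemma majorants} (2), it is a $5\eps$-majorant of $\varphi$ once $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main approximation}]
Assume $\varphi\leq-2$. Let $f$ be a function with analytic singularities and $\varphi\leq f\leq-1$, and let $\eta>0$. We claim that every $\eps$-majorant of $\varphi$ is at most $(1-\eta)f$ if $\eps$ is small.

Write $f=a\log|\fa|+O(1)$. Since $|\fa|$ is Lipschitz, for all large $K$ we have $M_f(x,Kf(x))\leq f(x)+C$ outside the poles, with $C$ independent of $K$. Near the compact set $\{f\geq-2C/\eta\}$, the function $f$ is uniformly continuous. So for $K\gg0$, $M_f(x,Kf(x))\leq(1-\eta/2)f(x)$ outside the poles. There, $\varphi^{[\eps]}\leq(1-\eta)f$ as soon as $\eps(1+K)\leq\eta/2$. The claim follows from (F1).

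By Theorem~\ref{thm majorant} and the claim, we can choose inductively $2^{-m}$-majorants $\psi_m$ with analytic singularities so that the functions $\varphi_m=(1-2^{-m})\psi_m$ decrease. By Lemma~\ref{lemma majorants} (2), $\varphi_m$ is an $\eps_m$-majorant of $\varphi$ with $\eps_m\to0$. This proves (2). Statement (1) follows because $M_\varphi(x,\tau)$ decreases to $\varphi(x)$ as $\tau\to-\infty$. Statement (3) follows from
\[
M_\varphi(x,\tau)\leq M_{\varphi_m}(x,\tau)\leq M_\varphi(x,\tau+1)+\eps_m(1-\tau).
\]

For (4), let $E$ lie on the smooth modification $\mu:X'\to X$. Work near a general point of $E$, where $E=\{z=0\}$ and $\mu$ is an isomorphism onto its image outside $E$, with one-point fibers. By inequality \eqref{eq loj} for $\mu$, there is $N$ so that, for $y\notin E$ near this point, the preimage of $\BB(\mu(y),|z(y)|^N)$ lies within $O(|z(y)|^2)$ of $y$. Since $\varphi\circ\mu\leq\nu_E(\varphi)\log|z|+O(1)$, statement (2) with $\tau=N\log|z(y)|$ gives
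\[
\nu_E(\varphi)-N\eps_m\leq\nu_E(\varphi_m)\leq\nu_E(\varphi).\qedhere
\]
\end{proof}

For instance, if all slopes of $\varphi$ vanish, then the functions $\varphi_m$ are smooth on $X$. Boucksom's description of the non-K\"ahler locus \cite{Bou04} also carries over, with his proof.

\begin{corollary}
Let $\mathcal K$ be the set of functions on $X$ that are $(\theta-\eps\omega)$-psh for some $\eps>0$, and assume $\mathcal K\neq\emptyset$. Then $\bigcap_{\varphi\in\mathcal K}\{x\mid s(\varphi,x)>0\}$ is the polar set of a member of $\mathcal K$ with analytic singularities.
\end{corollary}

\begin{proof}
The polar set of a function with analytic singularities is the set where its slope is positive. By Main Theorem~\ref{main approximation}, each member of $\mathcal K$ is dominated by a member with analytic singularities. A regularized maximum of two such members is another one, and its polar set is the intersection of theirs. Analytic subsets of $X$ satisfy the descending chain condition, so there is a smallest such polar set.
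\end{proof}

The conclusion of Main Theorem~\ref{main approximation} fails when $X$ is locally reducible, even for normal crossings.

\begin{example}
Let $X\subseteq\PP^3$ be the union of two planes, given by $w_1w_2=0$ in affine coordinates $(z,w_1,w_2)$. Let $g(w)=-\sqrt{-\log|w|}$ for $|w|\leq1/e$, and $g(w)=\frac12(\log|w|-1)$ otherwise. This function is subharmonic. Subtracting the Fubini--Study potential from $\max\{\log|z|,g(w_2)\}$ gives an $\omega_{\FS}$-psh function $\varphi$ on $X$.

On the line $z=w_1=0$, the function $\varphi$ has Lelong number zero at the origin. So any $\psi\geq\varphi$ with analytic singularities is bounded near the origin of $X$. Let $E$ be the line $z=0$ in the plane $w_2=0$. Then $\nu_E(\psi)=0$, while $\nu_E(\varphi)=1$.
\end{example}

\end{document}
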